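\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\mE{{\mathbb E}}\def\mH{{\mathbb H}}\def\mN{{\mathbb N}}
\def\mR{{\mathbb R}}\def\mT{{\mathbb T}}\def\mZ{{\mathbb Z}}
\def\cB{{\mathcal B}}\def\cE{{\mathcal E}}\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}\def\cO{{\mathcal O}}\def\cZ{{\mathcal Z}}
\def\sD{{\mathscr D}}\def\sM{{\mathsf M}}\def\sN{{\mathsf N}}
\def\dif{{\mathord{{\rm d}}}}\def\curl{\operatorname{curl}}
\def\eps{\epsilon}\def\<{\langle}\def\>{\rangle}
\allowdisplaybreaks

\begin{document}
\title[Navier-Stokes equations with fractional noise]
{Ergodicity of the 2D Navier-Stokes Equations Driven by Degenerate
Fractional Brownian Motions}
\author{Claude}
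\date{Autonomous unpublished manuscript}

\begin{abstract}
We first prove an abstract theorem on convergence to equilibrium for
dissipative systems driven by a fractional Brownian motion with Hurst index
$H\in(0,1)$. We then apply it to the Navier-Stokes equations on the
two dimensional torus, forced on as few as four Fourier modes. For every
viscosity and every $H$ there is exactly one stationary solution, and it
attracts the law of every solution at the rate $\exp(-ct^{\min\{1,2-2H\}})$.
Finally, for dissipative SDEs with Lipschitz drift and additive fractional
noise, we improve Hairer's polynomial rate in total variation to an
exponential one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has two goals. The main one is to extend the ergodic theorem of
Hairer and Mattingly to noise with long memory. On the torus $\mT^2$ consider
\begin{equation}\label{NS}
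\dif u=\big[\nu\Delta u-(u\cdot\nabla)u-\nabla\pi\big]\dif t+Q\,\dif B(t),
\qquad \operatorname{div}u=0,
\end{equation}
where $B$ is a $d$-dimensional fractional Brownian motion (abbrev. fBm) with
Hurst index $H\in(0,1)$, and $Q$ excites finitely many Fourier modes, chosen
independently of $\nu$. We prove that \eqref{NS} has a unique stationary
solution, and that the law of every solution approaches it at the rate
$$
\exp(-ct^\beta),\qquad \beta:=\min\{1,2-2H\}
$$
(Theorem \ref{ThNS}). The second goal is to show that dissipative SDEs with
Lipschitz drift and additive fractional noise converge exponentially fast in
total variation, for every $H$ (Theorem \ref{ThSDE}).

For $H=1/2$, the case where all determining modes are forced is surveyed in
\cite{KS}. Hairer and Mattingly proved uniqueness of the invariant measure
under degenerate forcing in \cite{HM1}, and exponential convergence in
\cite{HM2}. Later works treat bounded degenerate noise which is independent on
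successive time intervals \cite{KNS}, and degenerate jump noise \cite{PZZ}.
All of these rely on the Markov property. Kuksin and Shirikyan \cite{KS2}
removed it for bounded stationary noises whose conditional laws forget the
past exponentially fast. An fBm is unbounded, and its memory decays only
polynomially. The Navier-Stokes equations with such a noise were solved in
\cite{FSV}. To our knowledge, for $H\neq1/2$ and small $\nu$, uniqueness of
the stationary solution was open even when all determining modes are forced.

In finite dimensions, the ergodic theory of equations driven by fBm goes back
to Hairer \cite{Ha}, who obtained the rate $t^{-\alpha}$, with $\alpha<1/8$ at
best. Rates of this type were extended to multiplicative noise in
\cite{FP,DPT}, and hypoelliptic equations were studied in \cite{HP}. The
faster rates that we know of need a drift which is nowhere expanding
\cite{PR}, or only slightly expanding \cite{LS}. The loss in \cite{Ha} occurs
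because each attempt at coupling changes the conditional law of the whole
future of the noise.

We share two tools with Zhang \cite{Zh}, who studied
well-posedness and large deviations on finite time intervals. There,
integration by parts turns an SPDE with fractional noise into a Volterra
equation, which is estimated like an ODE, in $L^p$ if necessary. A
variational formula then reduces exponential estimates to simple bounds for
a controlled equation. We write \eqref{NS} in the same Volterra form, and
likewise use the variational formula, in Lemmas \ref{LeDec} and \ref{LeExp}. The
formula provides exponential moments for the rate of separation
of two solutions, and the cost of a control provides the exponent $\beta$.

Our proof rests on a splitting of the fBm into i.i.d. smooth bumps and an
independent remainder. We couple only the bumps. Thus an attempt at coupling
leaves the future of the noise untouched, and all the memory is carried by a
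remainder which the two solutions share. Several tools come from elsewhere.
The local stabilization in Subsection \ref{Sub1} follows \cite{Sh,KNS}. The
use of the roughness of the noise in Lemma \ref{LeH4} follows \cite{MP,HP}.
Lemma \ref{LeDec} is a Gaussian Brascamp-Lieb inequality (cf. \cite{CDP}),
proved by Lehec's argument \cite{Le}. Lemma \ref{LeExp} is a variant of the
tail estimate of \cite{CLL}.

The paper is arranged as follows. In Section 2 we recall the variational
formula and prove three lemmas on fBm. In Section 3 we prove the abstract
theorem. In Section 4 we verify its hypotheses for \eqref{NS}. In Section 5
we treat SDEs.

\vspace{2mm}
\textsc{Convention}: The letters $c,C$ stand for positive constants that may
vary between formulas, whereas numbered constants stay fixed. We write
$x\preceq y$ for $x\leq Cy$.

\section{Preliminaries}

Let $E:=\{\eta\in C([0,1];\mR^d):\eta(0)=0\}$ with the uniform norm, and
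$\sD:=C_c^\infty((0,1);\mR^d)$. The \emph{blocks} of a continuous path $h$ on
$\mR$ are
$$
h_k:=h(k+\cdot)-h(k)\in E,\qquad k\in\mZ.
$$
Paths of the noise are considered modulo constants.

\subsection{A variational formula}
Let $X$ be a continuous centered Gaussian process with Cameron-Martin space
$\cH_X$. Realize $X$ as the value at time $1$ of a Brownian motion with values
in the path space. The following formula is due to \cite{BD,BuD}.

\begin{theorem}\label{ThVar}
For every bounded Borel function $G$,
$$
\log\mE e^{G(X)}=\sup_v\mE\Big[G\Big(X+\int_0^1v(s)\dif s\Big)
-\frac12\int_0^1\|v(s)\|_{\cH_X}^2\dif s\Big],
$$
where $v$ runs over the square integrable predictable $\cH_X$-valued processes.
\end{theorem}

\subsection{Splitting and decoupling of fBm}
Let $B$ be a two-sided $d$-dimensional fBm. The sequence $(B_k)$ is stationary
and ergodic, since it is Gaussian and its covariances tend to zero. The
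Cameron-Martin space $\cH$ of $B$ has the norm
$$
\|h\|_\cH^2=c_H\int_\mR|\tau|^{2H-1}|\widehat{\dot h}(\tau)|^2\dif\tau .
$$
In particular, $W^{s,2}(\mR)\hookrightarrow\cH$ for $s\geq H+\frac12$, and
$h\in\cH$ whenever $\dot h\in C_c^\infty(\mR)$.

\begin{lemma}\label{LeSplit}
Let $F\subset\sD$ be a subspace of dimension $N\in\mN$. There exist a linear
bijection $\phi:\mR^N\to F$, i.i.d. standard Gaussian vectors
$(\xi_k)_{k\in\mZ}$ in $\mR^N$, and a continuous centered Gaussian process $Z$
independent of them, such that
$$
B_k:=Z_k+\phi(\xi_k),\qquad k\in\mZ,
$$
are the blocks of an fBm. Moreover, $(Z_k)$ is stationary, and $\cH_Z=\cH$
with equivalent norms.
\end{lemma}
\begin{proof}
Take any linear bijection $\phi$, and let $\Phi x$ be the path with blocks
$\phi(x_k)$. The bumps have disjoint supports, so
$$
\|\Phi x\|_\cH\preceq\|\Phi x\|_{W^{2,2}}\preceq\|x\|_{l^2}.
$$
After multiplying $\phi$ by a small number, $\|\Phi\|_{l^2\to\cH}\leq1/2$.
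For every finite linear combination $\ell$ of increments we then have
$$
\mE\,\ell(\Phi\xi)^2=\|\ell\circ\Phi\|^2_{l^2}
\leq\tfrac14\|\ell\|_{\cH^*}^2=\tfrac14\mE\,\ell(B)^2.
$$
Hence ${\rm Cov}(B)-{\rm Cov}(\Phi\xi)$ is a covariance. It lies between
$\frac34{\rm Cov}(B)$ and ${\rm Cov}(B)$, and is invariant under integer
shifts. Let $Z$ be a Gaussian process with this covariance. It has a
continuous version by Kolmogorov's criterion.
\end{proof}

\begin{lemma}\label{LeDec}
Let $(\alpha_k)$ be an i.i.d. sequence independent of $Z$, and
$\omega_k:=(Z_k,\alpha_k)$. For each $T\in\mN$ there is $C_T\geq1$ with the
following property. If $G$ is a Borel function,
$G_j:=G(\omega_{jT},\dots,\omega_{jT+T-1})$ and $\mE e^{G_0}<\infty$, then
$$
\mE\exp\Big(\frac1{\lambda_n}\sum_{j=0}^{n-1}G_j\Big)
\leq\big(\mE e^{G_0}\big)^{n/\lambda_n},
\qquad \lambda_n:=C_Tn^{1-\beta},\quad n\in\mN.
$$
\end{lemma}
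\begin{proof}
By truncation we may assume that $G$ is bounded. Integrating out the
$\alpha_k$ and using Jensen's inequality, we may also assume that $G$ depends
only on the blocks of $Z$.

For $h\in\cH$ write $h=h^\sharp+h^\flat$, where
$h^\sharp\in W^{H+1/2,2}(\mR)$ carries the frequencies $|\tau|>1$. Take
$\chi\in C_c^\infty(-T,2T)$ equal to $1$ on $[0,T]$, and set
$$
\chi_j:=\chi(\cdot-jT),\qquad
P_jh:=\chi_j\cdot\big(h^\sharp+h^\flat-h^\flat(jT)\big).
$$
Then $P_jh-h$ is constant on $[jT,(j+1)T]$. The inequality
$\sum_j\|\chi_jf\|^2_{W^{s,2}}\preceq\|f\|^2_{W^{s,2}}$ is clear for $s=0,2$,
and follows for $0<s<2$ by interpolation. Therefore
$$
\sum_{j=0}^{n-1}\|P_jh\|_\cH^2\preceq\|h^\sharp\|^2_{W^{H+1/2,2}}
+\|\ddot h^\flat\|^2_{L^2(\mR)}+\|\dot h^\flat\|^2_{L^2(-T,(n+1)T)}.
$$
The first two terms are at most $C\|h\|_\cH^2$. In the third, the frequencies
$1/n\leq|\tau|\leq1$ contribute at most $Cn^{1-\beta}\|h\|_\cH^2$ by
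Plancherel's identity. By the Cauchy-Schwarz inequality, the part of
$\dot h^\flat$ with frequencies $|\tau|<1/n$ is uniformly bounded by
$Cn^{H-1}\|h\|_\cH$. So it contributes at most $Cn^{2H-1}\|h\|_\cH^2$. Thus,
for a suitable $C_T$,
$$
\sum_{j=0}^{n-1}\|P_jh\|^2_{\cH_Z}\leq\lambda_n\|h\|^2_{\cH_Z}.
$$
For any control $v$, Theorem \ref{ThVar} applied to each $G_j$ now gives
\begin{align*}
&\mE\Big[\frac1{\lambda_n}\sum_jG_j\Big(Z+\int_0^1v\Big)
-\frac12\int_0^1\|v\|_{\cH_Z}^2\Big]\\
&\quad\leq\frac1{\lambda_n}\sum_j\mE\Big[G_j\Big(Z+\int_0^1P_jv\Big)
-\frac12\int_0^1\|P_jv\|_{\cH_Z}^2\Big]
\leq\frac n{\lambda_n}\log\mE e^{G_0}.
\end{align*}
Take the supremum over $v$ and use Theorem \ref{ThVar} again.
\end{proof}

\subsection{Exponential moments of the truncated variation}
For $\eps>0$ and $\eta\in E$, set
$$
\sN_\eps(\eta):=\inf\big\{\|\eta-\zeta\|_\infty+\|\dot\zeta\|_{L^1}:
\ \zeta\in E\cap W^{1,1},\ \|\eta-\zeta\|_\infty<\eps\big\}.
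$$
This function is finite and upper semicontinuous, hence bounded on compact
sets. From the definition,
\begin{equation}\label{N1}
\sN_\eps(\eta)\leq\|\eta\|_\infty\ \mbox{ if }\|\eta\|_\infty<\eps,\qquad
\sN_\eps(\eta+\varphi)\leq\sN_\eps(\eta)+\|\dot\varphi\|_{L^1},
\quad\varphi\in\sD,
\end{equation}
and $\sN_{2\eps}(\eta+\eta')\leq\sN_\eps(\eta)+\sN_\eps(\eta')$. Interpolating
$\eta$ linearly between the successive times at which it has moved by
$\eps/3$, we get for every $q\geq1$
\begin{equation}\label{N2}
\sN_\eps(\eta)\leq C_{\eps,q}\big(1+\|\eta\|_{q\text{-var}}^q\big).
\end{equation}
There is $q\in[1,2)$ such that
$\|h_0\|_{q\text{-var}}\preceq\|h\|_\cH$ for all $h\in\cH$. For $H\geq1/2$
take $q=1$. For $H<1/2$ any $q>(H+\frac12)^{-1}$ will do, by the variation
embedding theorem of \cite{FV}. From now on we fix such a $q$ and a number
$$
a\in(1,2/q).
$$

\begin{lemma}\label{LeExp}
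For all $\eps,\lambda>0$ we have $\mE\exp(\lambda\sN_\eps(B_0)^a)<\infty$.
\end{lemma}
\begin{proof}
By \eqref{N2} and $qa<2$, for every $h\in\cH$,
$$
\lambda\sN_\eps(B_0+h_0)^a
\leq C\big(1+\sN_{\eps/2}(B_0)^a+\|h\|_\cH^{qa}\big)
\leq C\big(1+\sN_{\eps/2}(B_0)^a\big)+\tfrac12\|h\|_\cH^2.
$$
Moreover $\mE\sN_{\eps/2}(B_0)^a<\infty$, by \eqref{N2} with an exponent larger
than $1/H$. Apply Theorem \ref{ThVar} to $n\wedge\lambda\sN_\eps^a$ and let
$n\to\infty$.
\end{proof}

\section{Abstract systems driven by fractional Brownian motions}

Let $\mH$ be a separable Hilbert space and $S:\mH\times E\to\mH$. In this
section we study
\begin{equation}\label{Sys}
u_{k+1}=S(u_k,B_k),\qquad k\geq0.
\end{equation}
Fix $\eps_0,C_0>0$, $\kappa\in(0,1)$ and $V:\mH\to[0,\infty]$, and write
$$
\sM(\eta):=\sN_{\eps_0}(\eta)^a,\qquad
\Lambda(x,\eta):=C_0(1+x+\sM(\eta)).
$$
We make the following assumptions.
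\begin{enumerate}[{\bf (H1)}]
\item $S$ is of class $C^2$, and its first two derivatives are bounded on
bounded sets. The operators $D_uS(u,\eta)$ are compact, and
$\|D_uS(0,0)\|<1$.
\item The sets $\{V\leq L\}$ are compact, $\|u\|^a\leq C_0V(u)$, and
$$
V(S(u,\eta))\leq\kappa V(u)+C_0\sM(\eta).
$$
\item For all $u,u'\in\mH$, $\eta\in E$ and $\varphi\in\sD$,
$$
\|S(u',\eta+\varphi)-S(u,\eta)\|
\leq e^{\Lambda(V(u),\eta)}\big(\|u'-u\|+\|\dot\varphi\|_{L^1}\big).
$$
\item There is a Borel set $E_0\subset E$ with $P(B_0\in E_0)=1$ such that
$D_\eta S(u,\eta)\sD$ is dense in $\mH$ for all $u\in\mH$ and $\eta\in E_0$.
\end{enumerate}

\begin{definition}
An initial value $u_0$ is called admissible if it is conditionally independent
of $B$ given $B^-:=B|_{(-\infty,0]}$.
\end{definition}
These are the generalized initial conditions of \cite{Ha}. Equivalently, up to
equality in law of $(u_0,B)$, the variable $u_0$ is a Borel function of $B^-$
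and of a uniform variable independent of $B$.

\begin{theorem}\label{ThAbs}
Assume {\bf (H1)}-{\bf (H4)}. There exist $T\in\mN$ and $c,C>0$ with the
following property. Let $u,u'$ solve \eqref{Sys} with admissible initial
values. Let $f:\mH\times E^\mN\to[0,1]$ be Borel and $1$-Lipschitz in its first
variable. Then for all $k\in T\mN$,
\begin{align*}
&\big|\mE f(u_k,(B_i)_{i\geq k})-\mE f(u'_k,(B_i)_{i\geq k})\big|\\
&\qquad\leq Ce^{-ck^\beta}+P(V(u_0)>ck)+P(V(u_0')>ck).
\end{align*}
\end{theorem}

\subsection{Coupling on one block}\label{Sub1}
Fix $\gamma\in(0,1)$ with $\|D_uS(0,0)\|<e^{-2\gamma}$. For $l\leq k$ put
$$
R^l_k:=C_0\sum_{l\leq i<k}\kappa^{k-1-i}\sM(B_i),\qquad
\bar R_k:=R_k^{-\infty}.
$$
By Lemma \ref{LeExp} and Jensen's inequality, $\bar R_0$ has all exponential
moments. Choose $L>0$ and a compact set $K\subset E_0$ such that
\begin{equation}\label{Ch1}
\mE\Big[\big(\Lambda(\bar R_0+1,B_0)+2\big)
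1_{\{\bar R_0+1>L\ {\rm or}\ B_0\notin K\}}\Big]\leq\gamma/6,
\end{equation}
and set $\Lambda_K:=2+\sup_{\eta\in K}\Lambda(L,\eta)<\infty$.

\begin{lemma}\label{LeFeed}
There exist a finite dimensional space $\{0\}\neq F\subset\sD$, a bounded
Lipschitz map $A:\mH\times E\to L(\mH;F)$ with bounded support, and a bounded
open set $\cO$ containing $(\{V\leq L\}\times K)\cup\{(0,0)\}$, such that
\begin{align*}
\|D_uS+D_\eta S\,A\|&\leq e^{-2\gamma}\quad\mbox{on $\cO$},\\
\|D_uS+D_\eta S\,A\|&\leq\max\{1,\|D_uS\|\}\quad\mbox{everywhere}.
\end{align*}
\end{lemma}
\begin{proof}
At each point of the compact set $(\{V\leq L\}\times K)\cup\{(0,0)\}$ there is
a bounded finite rank operator $A'$ with values in $\sD$ such that
$$
\|D_uS+D_\eta S\,A'\|<e^{-2\gamma}.
$$
At $(0,0)$ take $A'=0$. At the other points, approximate the compact operator
$D_uS$ by a finite sum $\sum_i\<\cdot,x_i\>y_i$, and then approximate each
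$y_i$ by means of {\bf (H4)}.

The strict inequality persists in a ball. Choose finitely many such balls
covering the compact set, with operators $A_i$. Take Lipschitz functions
$\chi_i\geq0$ vanishing outside these balls, such that $\sum\chi_i\leq1$, with
equality on a neighbourhood $\cO$ of the compact set. Then
$A:=\sum\chi_iA_i$ has both properties by convexity.
\end{proof}

We apply Lemma \ref{LeSplit} to this $F$, and choose $r\geq2$ with
\begin{equation}\label{Ch2}
\Lambda_KP(|\xi_0|>r-1)\leq\gamma/6.
\end{equation}
In the next lemma, $\xi$ is standard Gaussian in $\mR^N$, the variables $U,U'$
are uniform on $(0,1)$, and all three are independent.

\begin{lemma}\label{LeCoup}
There are $C_1,C_2\geq1$ such that the following holds for every small enough
$\delta_*>0$. There is a Borel function $\tilde\xi$ of
$(u,\tilde u,z,\xi,U,U')$ which is standard Gaussian for each fixed
$(u,\tilde u,z)\in\mH^2\times E$. With
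$$
\eta:=z+\phi(\xi),\quad\delta:=\|\tilde u-u\|,\quad
\delta':=\|S(\tilde u,z+\phi(\tilde\xi))-S(u,\eta)\|,
$$
it satisfies:
\begin{enumerate}[(i)]
\item $|\tilde\xi-\xi|\leq2r$, and $\tilde\xi=\xi$ if $\delta>\delta_*$;
\item if $\delta\leq\delta_*$, $(u,\eta)\in\cO$, $|\xi|\leq r-1$ and
$U>C_1\delta_*$, then $\delta'\leq e^{-\gamma}\delta$;
\item if $\delta\leq\delta_*$, then
$$
\delta'\leq\delta\exp\Big(\Lambda(V(u),\eta)+1
+1_{\{U\leq C_1\delta_*\}}\log(C_2/U)\Big).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
If $\delta=0$ or $\delta>\delta_*$, put $\tilde\xi=\xi$. Otherwise, let
$\chi:\mR^N\to[0,1]$ be Lipschitz, equal to $1$ for $|\xi|\leq r-1$ and to $0$
for $|\xi|\geq r$. Define
$$
\Psi(\xi):=\xi+\chi(\xi)\,\phi^{-1}\big(A(u,z+\phi(\xi))(\tilde u-u)\big).
$$
The uniform norm and the Lipschitz constant of $\Psi-{\rm id}$ are at most
$C\delta$, uniformly in $(u,z)$. For small $\delta_*$, the map $\Psi$ is thus a
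bi-Lipschitz bijection of $\mR^N$. It is the identity outside $\{|\xi|<r\}$, so
it maps this ball onto itself.

Let $\Gamma$ be the law of $\xi$ conditioned on $|\xi|<r$. The change of
variables formula gives $\Psi_*\Gamma\leq(1+C_1\delta)\Gamma$. Hence
$$
\Gamma=(1-C_1\delta)\Psi_*\Gamma+C_1\delta\,\Gamma'
$$
for a probability measure $\Gamma'$ on the ball, which depends measurably on
the parameters. If $|\xi|<r$ and $U\leq C_1\delta$, use $U'$ to draw
$\tilde\xi$ from $\Gamma'$. Otherwise put $\tilde\xi=\Psi(\xi)$. Then
$\tilde\xi$ is standard Gaussian and (i) holds.

Suppose that $U>C_1\delta$. If $(u,\eta)$ is outside $\cO\cup{\rm supp}A$, then
$\tilde\xi=\xi$, and (iii) follows from {\bf (H3)}. On the bounded set
$\cO\cup{\rm supp}A$, Taylor's formula gives
$$
\delta'\leq\big(\|D_uS+\chi(\xi)D_\eta S\,A\|+C\delta\big)\delta,
$$
with the operators evaluated at $(u,\eta)$. By {\bf (H3)},
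$\|D_uS\|\leq e^{\Lambda(V(u),\eta)}$. So Lemma \ref{LeFeed} and convexity
yield (ii) and (iii) for small $\delta_*$.

If $U\leq C_1\delta$, then {\bf (H3)} and (i) give
$$
\delta'\leq e^{\Lambda(V(u),\eta)}(\delta+C)
\leq e^{\Lambda(V(u),\eta)}\,\delta\,C_2/U,
$$
which proves (iii) in this case too.
\end{proof}

Since $C_1,C_2$ do not depend on $\delta_*$, we can fix $\delta_*<1/C_1$ so
small that
\begin{equation}\label{Ch3}
\mE\big[(\Lambda_K+\log(C_2/U))1_{\{U\leq C_1\delta_*\}}\big]\leq\gamma/6.
\end{equation}
For $x\geq0$, $\omega=(z,\xi,U)$ and $\eta=z+\phi(\xi)$, define
\begin{align*}
g(x,\omega):={}&-\gamma+(\Lambda(x,\eta)+2)1_{\{x>L\ {\rm or}\ \eta\notin K\}}\\
&+\Lambda_K1_{\{|\xi|>r-1\}}
+(\Lambda_K+\log(C_2/U))1_{\{U\leq C_1\delta_*\}}.
\end{align*}
Using (ii) if all three indicators vanish, and (iii) otherwise, we obtain
\begin{equation}\label{Step}
\delta'\leq e^{g(x,\omega)}\delta\qquad
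\mbox{whenever $\delta\leq\delta_*$ and $V(u)\leq x$}.
\end{equation}
The function $g$ is nondecreasing in $x$, and
\begin{equation}\label{gy}
g(x+y,\omega)\leq g(x+1,\omega)+(\Lambda_K+C_0)y,\qquad x,y\geq0.
\end{equation}
Indeed, for $y\leq1$ this is monotonicity. For $y>1$, raising the first
argument from $x+1$ to $x+y$ adds at most $C_0y$ if the first indicator already
equals one, and at most $\Lambda_K+C_0y$ if it does not.

\subsection{Contraction on a long interval}
Let $(U_k,U'_k)_{k\in\mZ}$ be independent uniform variables, independent of $Z$
and $(\xi_k)$, and put $\omega_k:=(Z_k,\xi_k,U_k)$. Starting from any pair
$(u_0,\tilde u_0)$ on which $V$ is finite, define
\begin{equation}\label{Pair}
u_{k+1}=S(u_k,Z_k+\phi(\xi_k)),\qquad
\tilde u_{k+1}=S(\tilde u_k,Z_k+\phi(\tilde\xi_k)),
\end{equation}
where $\tilde\xi_k$ is the function of
$(u_k,\tilde u_k,Z_k,\xi_k,U_k,U_k')$ given by Lemma \ref{LeCoup}. Write
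$$
\delta_k:=\|u_k-\tilde u_k\|,\quad D_k:=1\wedge(\delta_k/\delta_*),\quad
\cE_k:=V(u_k)+V(\tilde u_k).
$$
By \eqref{N1} and Lemma \ref{LeCoup}(i),
$\sM(Z_k+\phi(\tilde\xi_k))\leq2\sM(B_k)+C$. So {\bf (H2)} gives, for
$0\leq l\leq k$,
\begin{equation}\label{En}
V(u_k)\leq\kappa^{k-l}V(u_l)+R^l_k,\qquad
\cE_k\leq\kappa^{k-l}\cE_l+3R^l_k+C_3.
\end{equation}

The point of the next lemma is that $G$ does not depend on the initial pair.

\begin{lemma}\label{LeWin}
There exist $T\in\mN$, $C_4>0$ and a Borel function
$G=G(\omega_0,\dots,\omega_{T-1})$ such that $\mE G<0$,
$\mE e^{s|G|}<\infty$ for some $s>0$, and
$$
D_Te^{C_4\cE_T}\leq e^G D_0e^{C_4\cE_0}
$$
for every initial pair.
\end{lemma}
\begin{proof}
We take $T=2M$, with $M$ large. No constant below depends on $M$ unless we say
so. Set
$$
\Sigma_k:=\sum_{i=0}^{k-1}g(R^0_i+1,\omega_i)\ \leq\
\bar\Sigma_k:=\sum_{i=0}^{k-1}g(\bar R_i+1,\omega_i),\qquad
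\Sigma^*:=\max_{0\leq k\leq2M}\Sigma_k.
$$
Each term of $\bar\Sigma_k$ is the sum of an integrable stationary functional
of $B$ and an integrable function of $(\xi_i,U_i)$. By the ergodic theorem and
\eqref{Ch1}-\eqref{Ch3}, the ratio $\bar\Sigma_k/k$ converges almost surely to
a number not exceeding $-\gamma/2$. Hence there is $J>0$ with
\begin{equation}\label{J}
P(\bar R_0\leq J)\geq\tfrac34,\qquad
P\Big(\sup_{k\geq0}\big(\bar\Sigma_k+\gamma k/4\big)\leq J\Big)\geq\tfrac34.
\end{equation}
Moreover $\Sigma^*/M\to0$ almost surely. This ratio is nonnegative and is
dominated by ergodic averages of an integrable function, so
\begin{equation}\label{oM}
\mE\Sigma^*=o(M).
\end{equation}

\emph{Step 1: a bound that always holds.} With
$C_5:=(\Lambda_K+C_0)/(1-\kappa)$ we have
\begin{equation}\label{Always}
D_k\leq D_0\exp(\Sigma^*+C_5\cE_0),\qquad0\leq k\leq2M.
\end{equation}
This is trivial if the right side is at least $1$. Otherwise
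$\delta_0<\delta_*$, and \eqref{Step}, \eqref{gy} and \eqref{En} show by
induction that
$$
\delta_k\leq\delta_0\exp\Big(\Sigma_k
+(\Lambda_K+C_0)\sum_{i=0}^{k-1}\kappa^i\cE_0\Big)<\delta_*.
$$

\emph{Step 2: a quiet stretch brings the solutions together.} Let
$$
\Omega':=\big\{\|B_i\|_\infty\leq\eps,\ |\xi_i|\leq1,\ U_i>C_1\delta_*
\ \mbox{ for }M\leq i<M+m\big\}.
$$
We claim that $m\in\mN$ and $\eps>0$ can be chosen so that on $\Omega'$,
\begin{equation}\label{Quiet}
\cE_M\leq1+3J+C_3\quad\Longrightarrow\quad
V(u_{M+m})\leq1,\quad D_{M+m}\leq e^{-J-1}.
\end{equation}
Choose $v\in(0,1)$ so small that $V(u)\leq v$ and $\|\eta\|_\infty\leq v$ imply
$\|u\|\leq\delta_*/2$ and $(u,\eta)\in\cO$. Choose $\eps<v\wedge\eps_0$ with
$C_0\eps^a/(1-\kappa)\leq v/2$. By \eqref{N1} and \eqref{En}, throughout the
stretch we have $R^M_k\leq v/2$ and $\cE_k\leq J':=4+3J+2C_3$.

Take $m_1$ with $\kappa^{m_1}J'\leq v/2$. Then $V(u_k)\leq v$ from time $M+m_1$
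to the end of the stretch. If $\delta_k>\delta_*$ for all
$M+m_1\leq k<M+2m_1$, then both solutions have the same noise on these blocks.
In that case $V(\tilde u_{M+2m_1})\leq v$, and so
$\delta_{M+2m_1}\leq\delta_*$. Thus $\delta_k\leq\delta_*$ for some
$k\in[M+m_1,M+2m_1]$. From that time on, Lemma \ref{LeCoup}(ii) applies at each
step of the stretch. Hence \eqref{Quiet} holds with
$m:=2m_1+\lceil(J+1)/\gamma\rceil$.

\emph{Step 3: an event of probability bounded below.} For $k\geq M+m$ consider
the condition
\begin{equation}\label{Hyp}
\sum_{i=M+m}^{k-1}g(R_i^{M+m}+1,\omega_i)\leq J-\frac\gamma4(k-M-m).
\end{equation}
Let $\Omega''$ be the event that $\bar R_M\leq J$ and \eqref{Hyp} holds for all
$k\geq M+m$. By \eqref{J}, stationarity and the monotonicity of $g$, we have
$P(\Omega'')\geq1/2$. Note that $\Omega''$ depends only on those $\omega_i$
with $i\notin[M,M+m)$.

The vectors $(h_i)_{M\leq i<M+m}$ with $\dot h\in C_c^\infty(M,M+m)$ are dense
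in the separable space $E^m$. So for one such $h$, the event
$$
\Omega''\cap\big\{\|Z_i-h_i\|_\infty<\eps/2\ \mbox{ for }M\leq i<M+m\big\}
$$
has positive probability. The translation $Z\mapsto Z-h$ leaves $\Omega''$
unchanged, and it preserves null sets because $h\in\cH_Z$. Hence the same
statement holds with $h=0$. The variables $(\xi_i,U_i)$, $M\leq i<M+m$, are
independent of this last event. It follows that
$$
p_0:=P(\Omega'\cap\Omega'')>0,
$$
and $p_0$ does not depend on $M$ by stationarity.

For $M>m$, let $\Omega_M$ be the part of $\Omega'$ where $R^0_M\leq J$ and
\eqref{Hyp} holds for $M+m\leq k\leq2M$. It depends only on
$\omega_0,\dots,\omega_{2M-1}$, and $P(\Omega_M)\geq p_0$.

\emph{Step 4: conclusion.} Take $M$ so large that $\kappa^{-M}\geq M\geq2$.
Suppose that $\Omega_M$ occurs and $\kappa^M\cE_0\leq1$. By \eqref{En}, the
hypothesis of \eqref{Quiet} holds. Then \eqref{Step}, \eqref{En} and
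\eqref{Hyp} give by induction
$$
D_k\leq D_{M+m}\,e^{J-\gamma(k-M-m)/4}<1,\qquad M+m\leq k\leq2M.
$$
If instead $\kappa^M\cE_0>1$, then $\cE_0\geq M\geq\gamma(M-m)/4$. Combining
these facts with \eqref{Always}, we find in all cases
$$
D_{2M}\leq D_0\exp\Big(\Sigma^*+J+(C_5+1)\cE_0
-\frac\gamma4(M-m)1_{\Omega_M}\Big).
$$
Put $C_4:=2(C_5+1)$. Since
$\cE_{2M}\leq\frac12\cE_0+3R^0_{2M}+C_3$, the desired inequality holds with
$$
G:=\Sigma^*+J+C_4(3R^0_{2M}+C_3)-\frac\gamma4(M-m)1_{\Omega_M}.
$$
By \eqref{oM}, $\mE G\leq o(M)-\gamma p_0(M-m)/4$, which is negative for large
$M$. For this $M$,
$$
|G|\leq C_M\sum_{i=0}^{2M-1}\big(1+\sM(B_i)+\log(1/U_i)\big).
$$
So $\mE e^{s|G|}<\infty$ for small $s$, by Lemma \ref{LeExp} and H\"older's
inequality.
\end{proof}

\subsection{Proof of Theorem \ref{ThAbs}}
Realize $u_0$ and $\tilde u_0:=u_0'$ as functions of $B^-$ and of one more
independent uniform variable $\upsilon$. Let $k=nT$. Run \eqref{Pair} up to
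time $k$, and set $\tilde\xi_i:=\xi_i$ for $i<0$ and for $i\geq k$. On the event
$\{\cE_0=\infty\}$ we set $\tilde\xi_i:=\xi_i$ for all $i$. Let
$$
\cG_i:=\sigma\big(Z,\upsilon,(\xi_j,U_j,U_j')_{j<i}\big).
$$
Both initial values are $\cG_0$-measurable. For $i\geq0$, the variable
$\tilde\xi_i$ is $\cG_{i+1}$-measurable and is standard Gaussian conditionally
on $\cG_i$. So $(\tilde\xi_i)_{i\geq0}$ is an i.i.d. sequence independent of
$\cG_0$. Let $\tilde B$ be the path with blocks $Z_i+\phi(\tilde\xi_i)$. Then
$(\tilde u_0,\tilde B)$ has the law of $(u_0',B)$, and $\tilde B_i=B_i$ for
$i\geq k$. Since $\delta_*<1$, the difference to be estimated is at most
$\mE D_k$.

Let $G_j:=G(\omega_{jT},\dots,\omega_{jT+T-1})$. Iterating Lemma \ref{LeWin},
we get
$$
D_k\leq\exp\Big(C_4\cE_0+\sum_{j=0}^{n-1}G_j\Big).
$$
Since $\mE G<0$, there are $s,c_1>0$ with $\mE e^{sG}\leq e^{-2sc_1}$. By
Lemma \ref{LeDec} applied to $sG$ and Chebyshev's inequality,
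$$
P\Big(\sum_{j=0}^{n-1}G_j\geq-c_1n\Big)\leq e^{-sc_1n/\lambda_n}
=e^{-cn^\beta}.
$$
Therefore
$\mE D_k\leq e^{-cn^\beta}+e^{-c_1n/2}+P(C_4\cE_0>c_1n/2)$, and the theorem
follows.\qed

\section{Application to stochastic Navier-Stokes equations}

Let $\mT^2=\mR^2/2\pi\mZ^2$. Let $\mH$ be the space of divergence free vector
fields in $L^2(\mT^2)$ with zero mean, $\|\cdot\|$ its norm, and $\Pi$ the
Leray projection. For $k\in\mZ^2\setminus\{0\}$ put
$e_k:=k^\perp e^{ik\cdot x}$. We impose the condition of \cite{HM1}:
\begin{enumerate}[{\bf (N)}]
\item The range of the linear map $Q:\mR^d\to\mH$ is the span of the real and
imaginary parts of $e_k$, $k\in\cZ_0$. Here
$\cZ_0=-\cZ_0\subset\mZ^2\setminus\{0\}$ is finite, generates the group
$\mZ^2$, and contains two vectors of different lengths.
\end{enumerate}
An example is $\cZ_0=\{\pm(1,0),\pm(1,1)\}$, with $d=4$.

As in \cite[Subsection 6.3]{Zh}, we integrate the noise by parts. For any
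continuous path $\eta$ with $\eta(0)=0$, equation \eqref{NS} with $\eta$ in
place of $B$ becomes the Volterra equation
\begin{equation}\label{Vol}
u(t)=e^{\nu t\Delta}u_0+Q\eta(t)+\int_0^te^{\nu(t-s)\Delta}
\big[\nu\Delta Q\eta(s)-\Pi(u(s)\cdot\nabla)u(s)\big]\dif s.
\end{equation}
Thus $u-Q\eta$ solves a Navier-Stokes system whose coefficients are smooth in
$x$ and continuous in $t$. We use the following classical facts about such
systems (cf. \cite{Te} and \cite[Chapter 2]{KS}).

For $u_0\in\mH$ there is a unique global solution, which is continuous in $\mH$
and locally square integrable in $W^{1,2}$. On bounded time intervals it is a
smooth function of $(u_0,\eta)$, with derivatives bounded on bounded sets. The
solution and the solutions of the linearized equation are continuous in every
Sobolev space at positive times, and the linearized flow is compact. Solutions
of the backward adjoint equation have the same regularity before the final
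time.

In particular, $S(u_0,\eta):=u(1)$ satisfies {\bf (H1)}, because
$D_uS(0,0)=e^{\nu\Delta}$. The main result is as follows.

\begin{definition}
A stationary solution of \eqref{NS} is a pair $(u,B)$ solving the equation on
the whole time axis, such that $u(0)$ is admissible and the law of
$(u(t+\cdot),B(t+\cdot)-B(t))$ does not depend on $t$.
\end{definition}

\begin{theorem}\label{ThNS}
Let $\nu>0$ and $H\in(0,1)$, and assume {\bf (N)}. Then \eqref{NS} has a
stationary solution, which is unique in law. Let $\mu$ be its law at time zero.
There are $c,C>0$ such that for all $u_0\in\mH$, all $t\geq0$ and all
$1$-Lipschitz $f:\mH\to[0,1]$, the solution starting from $u_0$ satisfies
$$
\Big|\mE f(u(t))-\int_\mH f\dif\mu\Big|
\leq C\exp\big(\|u_0\|^2-c\,t^{\min\{1,2-2H\}}\big).
$$
\end{theorem}

\subsection{Pathwise estimates in $L^p$}
Let $p:=a/(a-1)>2$ and $V(u):=\|\curl u\|_{L^p}^a$. For small $H$ the number
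$a$ is close to $1$, so we have to work with large $p$.

\begin{lemma}\label{LeEst}
For small $\eps_0$ and suitable $C_0,\kappa$, conditions {\bf (H2)} and
{\bf (H3)} hold. Moreover, the solution of \eqref{Vol} satisfies
\begin{equation}\label{Sm}
\sup_{t\in[0,1]}V(u(t))\preceq V(u_0)+\sM(\eta),\qquad
V(u(1))\preceq\|u_0\|^a+\sM(\eta).
\end{equation}
\end{lemma}
\begin{proof}
Let $\zeta$ be as in the definition of $\sN_{\eps_0}(\eta)$, with
$\eps_0\leq1$. Put
$$
z:=Q(\eta-\zeta),\quad v:=u-z,\quad w:=\curl v,\quad
n(t):=|\eta(t)-\zeta(t)|+|\dot\zeta(t)|.
$$
Then
$$
\partial_tw+u\cdot\nabla w=\nu\Delta w+\nu\Delta\curl z
-u\cdot\nabla\curl z+\curl Q\dot\zeta.
$$
For functions $w$ with zero mean we have
$\int|w|^p\preceq\int|w|^{p-2}|\nabla w|^2$. Indeed, if this failed along a
normalized sequence, then $|w|^{p/2}{\rm sgn}\,w$ would converge in $L^2$ to a
nonzero constant along a subsequence. Then $w$ would converge in $L^p$ to a
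nonzero constant, which is impossible.

Test the equation with $|w|^{p-2}w$ and use
$\|u\|_{L^p}\preceq\|w\|_{L^p}+|\eta-\zeta|$. We get
\begin{equation}\label{Lp}
\frac{\dif}{\dif t}\|w\|_{L^p}\leq-(2c-C\eps_0)\|w\|_{L^p}+Cn(t)
\leq-c\|w\|_{L^p}+Cn(t)
\end{equation}
for small $\eps_0$. Integrating and taking the infimum over $\zeta$ gives
$$
\|\curl u(t)\|_{L^p}\leq e^{-ct}\|\curl u_0\|_{L^p}+C\sN_{\eps_0}(\eta),
\qquad t\in[0,1].
$$
By the convexity of $x\mapsto x^a$, this yields the inequality in {\bf (H2)}
and the first bound in \eqref{Sm}. The rest of {\bf (H2)} follows from the
theorems of Rellich and Poincar\'e.

In the same way, for small $\eps_0$,
$$
\frac{\dif}{\dif t}\|v\|^2+\nu\|\nabla v\|^2\preceq n(t)\|v\|,\qquad
\frac{\dif}{\dif t}\|w\|^2+\nu\|\nabla w\|^2\preceq n(t)\|w\|.
$$
Let $Y:=\|u_0\|+\|\eta-\zeta\|_\infty+\|\dot\zeta\|_{L^1}$. The first inequality
gives a time $t_1\in(0,\frac12)$ with $\|w(t_1)\|\preceq Y$. The second then
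gives a time $t_2\in(\frac12,1)$ with
$\|w(t_2)\|_{L^p}\preceq\|\nabla w(t_2)\|\preceq Y$. Now \eqref{Lp} on
$[t_2,1]$ proves the second bound in \eqref{Sm}.

Finally, let $u'$ be the controlled solution driven by $\eta+\varphi$, and
$y:=u'-u$. Then
$$
\frac12\frac{\dif}{\dif t}\|y\|^2+\nu\|\nabla y\|^2
\leq\|\nabla u\|_{L^p}\|y\|_{L^{2a}}^2+C|\dot\varphi|\,\|y\|.
$$
We have $\|y\|^2_{L^{2a}}\preceq\|y\|^{2/a}\|\nabla y\|^{2/p}$ and
$\|\nabla u\|_{L^p}\preceq\|\curl u\|_{L^p}$. So Young's inequality gives
$$
\frac{\dif}{\dif t}\|y\|\preceq V(u(t))\|y\|+|\dot\varphi|.
$$
Gronwall's lemma and \eqref{Sm} prove {\bf (H3)}.
\end{proof}

\subsection{Controllability of the linearized equation}

\begin{lemma}\label{LeH4}
Under {\bf (N)}, condition {\bf (H4)} holds.
\end{lemma}
\begin{proof}
For rational $t\in(0,1)$ and large $n$, let $s_n(t)$ be the smallest singular
value of the $d\times d$ matrix with rows $\eta(t+i/n)-\eta(t)$,
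$1\leq i\leq d$. For $\eta=B_0$, the variable $n^Hs_n(t)$ is almost surely
positive, and its law does not depend on $n$. Since $H<1$, the set
$$
E_0:=\Big\{\eta:\ \limsup_{n\to\infty}ns_n(t)=\infty
\mbox{ for all rational }t\in(0,1)\Big\}
$$
has full measure. For $\eta\in E_0$ and $b:(0,1)\to\mR^d$,
\begin{equation}\label{Rough}
b\in C^1\ \mbox{ and }\ b\cdot\eta\in C^1\quad\Longrightarrow\quad b\equiv0.
\end{equation}
Indeed, in this case $b(t)\cdot(\eta(s)-\eta(t))=O(|s-t|)$. Thus
$|b(t)|s_n(t)=O(1/n)$ at every rational $t$, and so $b(t)=0$.

Fix $u_0\in\mH$ and $\eta\in E_0$. Put
$\cB(u,y):=\Pi[(u\cdot\nabla)y+(y\cdot\nabla)u]$, and let $J_{s,t}$ be the flow
of $\partial_ty=\nu\Delta y-\cB(u,y)$. Then
$$
D_\eta S(u_0,\eta)\varphi=\int_0^1J_{t,1}Q\dot\varphi(t)\dif t,
\qquad\varphi\in\sD.
$$
Suppose that $f$ is orthogonal to all these vectors, and set
$\psi(t):=J_{t,1}^*f$. Then $Q^*\psi$ is constant on $(0,1)$. That is,
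$\<\psi,e_k\>$ is constant for $k\in\cZ_0$, where the pairing is extended
bilinearly to complex fields.

By their equations, $\psi$ and $v:=u-Q\eta$ are of class $C^1$ on $(0,1)$ with
values in every Sobolev space. If $\<\psi,e_l\>$ is constant for some $l$,
differentiation gives
$$
\<\psi(t),\nu\Delta e_l-\cB(v(t),e_l)\>=\<\psi(t),\cB(Q\eta(t),e_l)\>.
$$
The left side is $C^1$, and the right side has the form $b\cdot\eta$ with
$b\in C^1$. Applying \eqref{Rough} to the real and imaginary parts, we get
$\<\psi,\cB(e_k,e_l)\>\equiv0$ for all $k\in\cZ_0$. Taking the curl shows that
$\cB(e_k,e_l)$ is a nonzero multiple of $e_{k+l}$ if $k^\perp\cdot l\neq0$ and
$|k|\neq|l|$. We have proved that for $k\in\cZ_0$,
\begin{equation}\label{Br}
\<\psi,e_l\>\mbox{ constant},\ \ k^\perp\cdot l\neq0,\ \ |k|\neq|l|
\quad\Longrightarrow\quad\<\psi,e_{k+l}\>\equiv0.
\end{equation}
By \cite[Section 4]{HM1}, under {\bf (N)} every point of $\mZ^2\setminus\{0\}$
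is reached from $\cZ_0$ by finitely many such steps $l\mapsto k+l$. So
$\<\psi,e_l\>$ is constant for every $l$.

Now let $j\neq0$. Choose $k\in\cZ_0$ not parallel to $j$, with $j\cdot k\leq0$.
Then $l:=j-k$ satisfies $|l|>|k|$ and $k^\perp\cdot l\neq0$. By \eqref{Br},
$\<\psi,e_j\>\equiv0$. Thus $\psi=0$ on $(0,1)$, and $f=\psi(1)=0$ by
continuity.
\end{proof}

\subsection{Proof of Theorem \ref{ThNS}}
By Lemmas \ref{LeEst} and \ref{LeH4}, Theorem \ref{ThAbs} applies. Write
$\theta_tB:=B(t+\cdot)-B(t)$, and let $\theta_t^+B$ be its restriction to
$\mR_+$. Let $u,u'$ be solutions with admissible initial values.

For $t\geq T+1$, write $t=s+k$ with $s\in[1,T+1)$ and $k\in T\mN$. The variable
$u(s)$ is admissible for the fBm $\theta_sB$. By \eqref{Sm} and {\bf (H2)},
$$
V(u(s))\preceq\|u(0)\|^a+\sum_{i=0}^T\sM(B_i),
$$
and likewise for $u'$. So Theorem \ref{ThAbs} and Lemma \ref{LeExp} give
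\begin{equation}\label{Two}
\begin{aligned}
&\big|\mE f(u(t),\theta_t^+B)-\mE f(u'(t),\theta^+_tB)\big|\\
&\qquad\leq Ce^{-ct^\beta}+P(\|u(0)\|^a>ct)+P(\|u'(0)\|^a>ct)
\end{aligned}
\end{equation}
for every Borel $f$ with values in $[0,1]$ that is $1$-Lipschitz in its first
variable. After increasing $C$, this holds for all $t\geq0$.

\emph{Uniqueness.} Apply \eqref{Two} to two stationary solutions and let
$t\to\infty$. We find that the law of $(u(0),B|_{\mR_+})$ is the same for both.
This law determines the law of $(u,B)$ on $\mR_+$, and by stationarity on
$\mR$.

\emph{Existence.} Let $u(0)=0$. By {\bf (H2)} and \eqref{Sm},
$\sup_{s\geq0}\mE\|u(s)\|^a<\infty$. Apply \eqref{Two} to $u$ and to
$u(s+\cdot)$, which is driven by $\theta_sB$. It shows that the laws of
$(u(t),\theta_t^+B)$ are Cauchy in the bounded Lipschitz metric as
$t\to\infty$, so they converge. The solution depends continuously on its data.
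Hence $(u(t+\cdot),\theta_tB)$ converges in law, for the topology of locally
uniform convergence on $\mR$. The limit solves \eqref{NS}, and its law is shift
invariant.

Admissibility means that
$$
\mE[f(u(0))G(B)]=\mE\big[f(u(0))\,\mE(G(B)|B^-)\big]
$$
for bounded continuous $f$ and bounded Borel $G$. This identity passes to the
limit. Indeed, the law of the noise is fixed, so both functions of $B$ can be
approximated in $L^1$ by bounded continuous ones, uniformly along the family.

\emph{Rate.} Let $u'$ be the stationary solution. By \eqref{Sm}, the variables
$V(u'(-n))$ are finite, and they are identically distributed. Letting
$n\to\infty$ in $V(u'(0))\leq\kappa^nV(u'(-n))+\bar R_0$, we obtain
$\|u'(0)\|^a\leq C_0\bar R_0$. So the last term in \eqref{Two} is at most
$Ce^{-ct}$. For deterministic $u_0$, the middle term is at most
$e^{1+\|u_0\|^2-ct}$, since $a<2$. This completes the proof.\qed

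\begin{remark}
The rate is exponential for all $H\leq1/2$. For $H>1/2$, the exponent $2-2H$
reflects the Cameron-Martin cost $t^{2-2H}$ of adding a constant force for a
time $t$. We do not claim that it is optimal for \eqref{NS}.
\end{remark}

\section{Application to SDEs with additive fractional noise}

Consider in $\mR^d$ the equation
\begin{equation}\label{SDE}
\dif X=b(X)\dif t+\sigma\,\dif B,
\end{equation}
under the following assumption.
\begin{enumerate}[{\bf (S)}]
\item The matrix $\sigma$ is invertible, $b$ is Lipschitz with constant $\ell$,
and for some $K_1,K_2>0$,
$$
\<b(x)-b(y),x-y\>\leq K_1-K_2|x-y|^2,\qquad x,y\in\mR^d.
$$
\end{enumerate}
This is the dissipativity condition of \cite{Ha}. For $H<1/2$, that paper also
allows drifts of polynomial growth, which we do not treat.

\begin{theorem}\label{ThSDE}
Let $H\in(0,1)$ and assume {\bf (S)}. There are $c,C>0$ such that any two
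solutions of \eqref{SDE} with admissible initial values satisfy
$$
\big\|{\rm Law}(X(t+\cdot))-{\rm Law}(X'(t+\cdot))\big\|_{TV}
\leq C\big(1+\mE|X(0)|+\mE|X'(0)|\big)e^{-ct}.
$$
\end{theorem}
In particular, one may take for $X'$ the stationary solution of \cite{Ha}.

\begin{proof}
The time change $t\mapsto\tau t$ multiplies $\ell,K_1,K_2$ by $\tau$ and
$\sigma$ by $\tau^H$. So we may assume that $\ell^2e^\ell\leq K_2/8$. Fix
$\psi\in C_c^\infty(0,1)$ with $0\leq\psi\leq1$ and $\int\psi=1/2$. By Lemma
\ref{LeSplit} with $F=\psi\mR^d$, we can write
$$
\sigma B_k=\sigma Z_k+\psi\xi_k,
$$
where the $\xi_k$ are now i.i.d. nondegenerate Gaussian vectors in $\mR^d$,
independent of $Z$.

Fix $z\in E$. Let $X^{y,\xi}$ be the solution on $[0,1]$ starting from $y$ and
driven by $\sigma z+\psi\xi$, and put $\Phi_y(\xi):=X^{y,\xi}(1)$. All the
constants below are independent of $z$. By Gronwall's lemma, $\Phi$ is
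Lipschitz in $(y,\xi)$. By {\bf (S)}, there are $R>0$ and $\kappa<1$ such that
\begin{equation}\label{Far}
|\Phi_x(\xi)-\Phi_y(\xi)|\leq\kappa|x-y|\qquad\mbox{if }|x-y|>R.
\end{equation}

Now let $|x-y|\leq R$, and $\rho:=X^{y,\xi}-X^{x,0}-\psi\xi$. Then
$$
\dot\rho=b(X^{x,0}+\psi\xi+\rho)-b(X^{x,0}),\qquad
|\rho|\leq e^\ell(R+\ell|\xi|).
$$
Distinguishing whether or not $s^2|\xi|^2\geq2K_1/K_2$, we get from {\bf (S)}
$$
\<b(w+s\xi)-b(w),\xi\>\leq C|\xi|-\tfrac12K_2s|\xi|^2,
\qquad w\in\mR^d,\ s\in[0,1].
$$
Therefore
\begin{align*}
\<\Phi_y(\xi)-\Phi_x(0),\xi\>=\<\rho(1),\xi\>
&\leq C|\xi|-\big(\tfrac14K_2-\ell^2e^\ell\big)|\xi|^2\\
&\leq C|\xi|-\tfrac18K_2|\xi|^2.
\end{align*}
By Brouwer's theorem, for a suitable constant $r$ the image of
$\{|\xi|\leq r\}$ under $\Phi_y$ contains the unit ball $O$ centered at
$\Phi_x(0)$. A Lipschitz map increases Lebesgue measure by at most a constant
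factor. Hence
$$
P(\Phi_y(\xi_0)\in A)\geq c\,{\rm Leb}(A)
\qquad\mbox{for all Borel }A\subset O,
$$
and the same holds for $y=x$. So there is a coupling $(\xi,\tilde\xi)$ of two
copies of $\xi_0$, measurable in $(x,y,z)$, such that
$$
P\big(\Phi_x(\xi)=\Phi_y(\tilde\xi)\big)\geq p_1>0,\qquad
\mE|\Phi_x(\xi)-\Phi_y(\tilde\xi)|\leq C_6.
$$

Use this coupling if $0<|x-y|\leq R$, and take $\tilde\xi=\xi$ otherwise. Let
$$
W(x,y):=1_{\{x\neq y\}}(1+\eps|x-y|),\qquad\eps:=p_1/(2C_6).
$$
Together with \eqref{Far}, the last two estimates give
$$
\mE W\big(\Phi_x(\xi),\Phi_y(\tilde\xi)\big)
\leq\max\Big\{1-\frac{p_1}2,\ \frac{1+\eps\kappa R}{1+\eps R}\Big\}W(x,y)
$$
for all $x,y,z$. Iterate this with $z=Z_k$. As in the proof of Theorem
\ref{ThAbs}, the second process $\tilde X$ has the law of $X'$. Moreover,
$$
P\big(X(k)\neq\tilde X(k)\big)\leq e^{-ck}\,\mE W(X(0),\tilde X(0)).
$$
Once the two processes meet at an integer time, they coincide forever. The
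theorem follows.
\end{proof}

\end{document}
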